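# Aspherical line arrangements whose groups are not good

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct complex line arrangements whose complements are aspherical and whose fundamental groups are not good in the sense of Serre. Goodness fails at every prime, already in degree two, so these complements are $K(\pi,1)$ spaces in the classical topology but not in the étale one. The examples are monomial reflection arrangements with three lines removed. We prove asphericity by a curvature count along the folds of a spherical diagram, and we find the obstruction to goodness on a Galois conjugate.

A group $G$ is *good* if the map $H^i(\hat G,V)\to H^i(G,V)$ is bijective for all $i$ and all finite $G$-modules $V$, where $\hat G$ is the profinite completion [Se1, I.2.6]. For an aspherical variety, this says that the algebraic fundamental group computes the étale cohomology. It has been asked whether the groups of hyperplane arrangements are good; see Suciu [Su, Question 4.2].

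Without a finiteness hypothesis there is a cheap obstruction. Stallings' group is the group of a line arrangement, cf. [FR2], and its $H^3(G,\mathbb F_p)$ is uncountable, whereas $H^3(\hat G,\mathbb F_p)$ is countable. The substantial case is therefore the aspherical one. Groups of fiber-type arrangements are good, being iterated extensions of finitely generated free groups. We show that the answer is negative for $K(\pi,1)$ arrangements in general. As Deligne found for certain arithmetic groups [D], a subgroup of finite index has a finite central extension which is not residually finite.

The proof has three ingredients.

– *A polygonal model of the universal cover.* We use the model of Falk [F] and Charney–Davis [CD]. The short cycles in its links were found by Appel–Schupp [AS] and Crisp [Cr].

– *A curvature count.* The weight tests of Gersten [G] and Falk [F] give angles to the corners of chambers. We first cut a spherical diagram along its folds, and give angles to the corners of the pieces. The dangerous pieces carry systems of half-planes similar to the locally consistent systems of Yoshinaga [Y], and these turn out to be contradictory.

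– *Galois conjugation.* Its use goes back to Serre [Se2]; conjugate line arrangements with different groups appear in [ACGM]. Our conjugate has a simple triangle, the obstruction to asphericity of Falk and Randell [FR1].

The examples are very large, and we have not tried to optimize the constants. We do not decide whether their groups are residually finite, nor whether groups of simplicial arrangements are good.

The arrangements are defined in §1, and the polygonal model in §2. Weights are introduced in §3. They are checked at the vertices in §4 and on the pieces in §5, which proves asphericity. In §6 we pass to the conjugate arrangement.

## §1.- Definition of the arrangements

Let $\zeta=e^{2\pi i/n}$ and $s\in\mathbb Z$. Let $\mathcal A(n,s)$ be the arrangement of $3n$ lines in $\mathbb P^2$ with equation
$$XYZ\cdot\frac{X^n-Y^n}{X-Y}\cdot\frac{Y^n-Z^n}{Y-Z}\cdot\frac{Z^n-X^n}{Z-\zeta^sX}=0,$$
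and let $M(n,s)$ be its complement.

In the real plane $\Pi=\{x+y+z=0\}$, consider the three families of *lattice lines* $x\in\mathbb Z$, $y\in\mathbb Z$, $z\in\mathbb Z$. We use the metric in which they cut $\Pi$ into equilateral triangles of side one. The lines with
$$x\in n\mathbb Z,\qquad y\in n\mathbb Z,\qquad z\in s+n\mathbb Z$$
are called *missing*. The other lattice lines form an arrangement $\mathcal L$. Let $N\subset\Pi\otimes\mathbb C$ be the complement of its complexification. The formulas
$$X/Y=e^{2\pi ix/n},\qquad Y/Z=e^{2\pi iy/n},\qquad Z/X=e^{2\pi iz/n}$$
define a covering $N\to M(n,s)$.

Until the end of §5 we assume
$$10^{10}\le s\le n-10^{10}.\tag{$*$}$$
Call a subset of $\Pi$ *small* if each coordinate varies by at most $10^9$ on it. By $(*)$, a small set meets at most two missing lines, and these are not parallel.

The chambers of $\mathcal L$ are bounded, and its vertices are double or triple. No triangular chamber has three double vertices.

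**Definition 1.1.** A triangular chamber with two double vertices is a *special triangle*, and its third vertex is its *apex*. The two chambers which contain the apex and share an edge with the triangle are its *flanks*.

Special triangles come in pairs, at the crossings of missing lines. At the crossing of $x=0$ and $y=0$ they are, in the coordinates $(x,y)$, the triangle with vertices $(1,1),(0,1),(1,0)$ and its negative. The apexes are $\pm(1,1)$. Each flank is a rhombus whose short diagonal lies on a missing line. No vertex belongs to two special triangles.

**Theorem 1.2.** *If $(*)$ holds, then $M(n,s)$ is aspherical.*

From it we will deduce the following.

**Main theorem 1.3.** *Let $n>2\cdot10^{10}$ be odd and $s=(n-1)/2$. Then $M(n,s)$ is aspherical and $G=\pi_1(M(n,s))$ is not good. More precisely, for every prime $p$:*

*(a) $H^3(\hat G,\mathbb F_p)\ne0$, while $H^3(G,\mathbb F_p)=0$.*

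*(b) There are a normal subgroup $G'$ with $G/G'\cong(\mathbb Z/p)^3$ and a class $\xi\in H^2(G',\mathbb F_p)$ whose restriction to every subgroup of finite index is non-zero.*

*(c) The map $H^2(\hat G,\mathbb F_p[G/G'])\to H^2(G,\mathbb F_p[G/G'])$ is not surjective, and the central extension of $G'$ by $\mathbb Z/p$ defined by $\xi$ is not residually finite.*

## §2.- A polygonal model and its links

The arrangement $\mathcal L$ decomposes $\Pi$ into open cells. For a cell $\sigma$, let $U_\sigma$ be the set of points of $N$ whose real part lies in the open star of $\sigma$. Let $N_\sigma\supset N$ be the complement of the complexified lines which contain $\sigma$.

The open star meets no other line, and it is star-shaped about any point $o\in\sigma$. The contractions centered at $o$ preserve $U_\sigma$ and $N_\sigma$, and they carry any compact subset of $N_\sigma$ into $U_\sigma$. Hence $U_\sigma\subset N_\sigma$ is a homotopy equivalence. It follows that $U_\sigma$ is aspherical and that $\pi_1(U_\sigma)$ injects into $\pi_1(N)$.

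Thus the components of the preimages of the $U_\sigma$ in the universal cover $\tilde N$ are contractible. They form a point-finite open cover, and the intersection of two of them is a union of members of this cover. By McCord's nerve theorem [Mc], $\tilde N$ is homotopy equivalent to the order complex of the poset which they form.

Ordered by reverse inclusion, this is the face poset of a polygonal complex $K$. There is a map $K\to\Pi$ sending each closed $2$-cell isomorphically onto a closed chamber. So it suffices to prove $\pi_2(K)=0$.

If $\pi_2(K)\ne0$, there is a *reduced spherical diagram* [G]. This is a cell decomposition $S$ of the $2$-sphere with a combinatorial map $S\to K$ under which the two faces at any edge have different images. We fix such a diagram and look for a contradiction. A vertex of $S$ is called double or triple according to its image in $\Pi$.

Consider an edge of $S$ over a line $\{\varphi=0\}$. Its two faces give two lifts of real chambers to $\tilde N$. In passing from the first to the second, $\arg\varphi$ changes by $e\pi$ for an integer $e\neq0$, the *label* of the passage.

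– If $e$ is even, the two faces lie over the same chamber, and the edge is a *fold*.

– If $e$ is odd, they lie on opposite sides of the line, and the edge is a *crossing*. We co-orient it towards the face with the larger argument.

Go once around a vertex of $S$ with $\ell$ faces, and let $e_1,\dots,e_\ell$ be the labels. The projected path turns around a vertex of $\mathcal L$. It keeps its sense of rotation at crossings and reverses it at folds.

**Lemma 2.1.**

*(i) The labels belonging to any one line add up to zero. In particular $\ell\ge4$ at a double vertex.*

*(ii) At a triple vertex, $\ell$ is even and $\ell\ge6$. If $\ell=6$, the labels are, up to a cyclic shift, $(e,\eta,\eta,-e,-\eta,-\eta)$ with $\eta=\pm1$.*

*(iii) At a triple vertex there is a crossing. If there are exactly two, the faces lie over two adjacent chambers, at least four over each.*

*Proof.* Part (i) holds because $\arg\varphi$ is single-valued on $\tilde N$.

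At a triple vertex, $N_\sigma$ is the complement of the reflection arrangement $A_2$. The lifts of its chambers correspond to the elements of the braid group $B_3=\langle a,b\mid aba=bab\rangle$. So $\ell$ is even and
$$a^{e_1}b^{e_2}\cdots b^{e_\ell}=1,\qquad \textstyle\sum e_j=0.$$
Let $B_3$ act on the Farey tessellation through $PSL_2(\mathbb Z)$, with $a$ fixing $\infty$ and $b$ fixing $0$. Applying the initial subwords to the edge $(0,\infty)$ gives a closed walk $v_1,\dots,v_\ell$ without backtracking. It turns through $e_j$ triangles at $v_j$.

If the walk were simple, all the $e_j$ would have the same sign. So a vertex is repeated, which forces $\ell\ge6$. If $\ell=6$, we may assume $v_1=v_4$. The walk then consists of two triangles, and the labels are $(e,\eta,\eta,e',\eta',\eta')$ with $\eta,\eta'=\pm1$.

We have $a^eb^\eta a^\eta=b^\eta a^\eta b^e$. If $\eta'=\eta$, the relation becomes $b^{2\eta}a^\eta b^{-4\eta}a^\eta=1$, which is too short. Hence $\eta'=-\eta$ and $e'=-e$. This proves (ii).

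There is a crossing because $a^2$ and $b^2$ freely generate a free group. If there are exactly two, they cross one ray in opposite directions. They separate two runs of faces, each of even length, over adjacent chambers. A run of length two would contain a single fold, on a line carrying no other label, against (i). $\square$

A triple vertex with $\ell=6$ is called *plain*. The lemma gives three rules for the co-orientations.

**C1.** At a double vertex with four crossings and no fold, or a plain vertex with no fold, opposite edges are co-oriented towards the same side of their line.

**C2.** At a plain vertex with no fold, the three resulting half-planes have a chamber in common.

**C3.** A plain vertex with a fold has exactly two folds, on opposite rays. The two crossings on either side of them are co-oriented in the same sense of rotation.

## §3.- Sheets and weights

Cut $S$ along all its folds, and call the resulting compact connected surfaces *sheets*. Each sheet maps to $\Pi$ by a branched immersion, and inherits a flat metric with interior cone angles in $2\pi\mathbb Z_{>0}$. The sphere has no such metric, so every sheet has a boundary.

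The folds at a vertex divide the faces around it into *sectors*. These are the boundary corners of the sheets, straight ones included. We write the angle of a sector as $k\pi/3$. At a triple vertex, $k$ is its number of faces. The Gauss–Bonnet formula for a sheet $P$ is
$$\sum_{\text{sectors of }P}(3-k)=6\chi(P)+6\beta(P),\tag{1}$$
where $\beta(P)\ge0$ is the total order of interior branching.

A sheet is *tight* if it is a single face over a special triangle, and all edges of $S$ at its two double vertices are folds.

**Definition 3.1.** The *weight* of a sector is $\theta=\min(k,8)$, with the following exceptions.

**W1.** If $k=5$, then $\theta=4$.

**W2.** The sector at the apex of a tight sheet has $\theta=0$.

**W3.** A sector with $k=1$ is *heavy*, and has $\theta=2$, in two cases: it is at a double vertex all of whose edges are folds, or it lies over a flank at the apex of the corresponding special triangle.

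**W4.** A sector with $k=3$ has $\theta=4$ if its vertex is double or plain, or if it contains a face over a special triangle.

**W5.** A sector with $k=7$ at a triple vertex is a *swallowtail*, and has $\theta=8$, if all the other sectors at that vertex are apexes of tight sheets.

The number of sectors is twice the number of folds. So Euler's formula gives
$$\sum_v\Big(8-\sum_{\text{at }v}\theta\Big)+\sum_P\Big(8\chi(P)-\sum_{\text{in }P}(4-\theta)\Big)=16,\tag{2}$$
where $v$ runs over the vertices lying on folds. We will show that no term of either sum is positive.

## §4.- The inequality at the vertices

**Proposition 4.1.** *At every vertex lying on a fold, the weights add up to at least $8$.*

*Proof.* The sectors are alternately *forward* and *backward*, according to their sense of rotation. Let $m_+\ge m_-$ be the numbers of crossings in the sectors of each kind. A sector with $j$ faces contains $j-1$ crossings.

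*Double vertices.* Here $4\mid m_+-m_-$. If there is no crossing, there are at least four sectors, each of weight $2$. A sector containing a crossing has weight at least $4$, so two such sectors suffice. If there is only one, it has at least five faces and weight at least $7$. Any other sector has weight at least $1$.

*Triple vertices with $m_+=m_-=m$.* By Lemma 2.1(iii), $m\ge1$.

If $m=1$, there are two sectors with $k=2$, and at least two sectors with $k=1$ over each of the two chambers. If neither chamber is special, the total is at least $4+4$. Otherwise one of them is a flank, and the total is at least $4+2\cdot2$.

If $m\ge2$, the sectors of each kind contribute at least $4$, unless all their crossings lie in one sector with $k=\theta=3$. In that case $m=2$, and all the faces lie over the three chambers of that sector. By W4, none of these chambers is special and $\ell\ge8$. Every sector then has $\theta\ge k$, so the total is at least $\ell\geq 8$.

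*Triple vertices with $m_+>m_-$.* Now $m_+\ge6$. Let $k_0$ be the largest size of a forward sector. If $k_0\ge8$ there is nothing to prove.

– If $k_0=7$, either another sector has positive weight or W5 applies.

– If $k_0=6$, another forward sector has weight at least $2$.

– If $k_0=5$, the other forward sectors contain at least two crossings, so they contribute at least $3$. The two backward sectors next to the sector of size five touch it over different chambers. So they are not both apexes of tight sheets, and the total is at least $4+3+1$.

– If $k_0\le4$, each forward sector has $\theta\ge\frac43(k-1)$. The total is at least $\frac43m_+\ge8$. $\square$

## §5.- The inequality on the sheets

Define the *gain* of a sector by $\gamma=k+1-\theta$. Definition 3.1 shows the following.

– All gains are non-negative.

– The gain is zero exactly in the cases W3, W4 and W5.

– If $k$ is odd and $\gamma=1$, then $k\in\{1,3,7\}$.

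By (1), the term of a sheet $P$ in (2) equals $2\chi(P)-6\beta(P)-\sum\gamma$. So it remains to prove the following.

**Proposition 5.1.** *No sheet is an unbranched disk of total gain at most $1$.*

*Proof.* Suppose that $P$ is such a sheet. Sectors of gain zero have odd $k$. By (1), the possible sector of gain one also has odd $k$.

**Step 1. Removal of swallowtails.** Let $q$ be the vertex of a swallowtail of $P$. Its first and last faces $T_1,T_2$ lie over the same special triangle. The two folds bounding it lie over the two different edges at the apex. They end at double vertices of tight sheets, where all edges are folds. So $P$ has a heavy corner at each of these two ends, and each $T_i$ has two edges on $\partial P$.

Delete $T_2$, and glue together the two boundary edges which now meet at $q$. They lie over the same edge of $\Pi$. The result is again a flat disk immersed in $\Pi$, with $q$ as an interior point of angle $2\pi$. The swallowtail and the two heavy corners have disappeared, and the other boundary angles are unchanged. We call the three vertices of $T_1$ *touched*.

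Do this for all swallowtails, and let $P'$ be the result. Apart from the possible sector of gain one, its non-straight corners are heavy. By Gauss–Bonnet there are two possibilities:

(T) $P'$ has three corners of angle $\pi/3$, so it is an equilateral triangle;

(H) $P'$ has five heavy corners $Q_1,\dots,Q_5$ and one corner $R$ of angle $7\pi/3$.

**Step 2. The shape in case (H).** A shortest path in $P'$ can bend only at $R$, so $P'$ is star-shaped about $R$. Let $r_0,\dots,r_7$ be the segments leaving $R$ in the lattice directions, with $Q_1\in r_0$ and $Q_5\in r_7$.

The sides $Q_1Q_2$, $Q_2Q_3$, $Q_3Q_4$ point in the directions of $r_2$, $r_4$, $r_6$, and the boundary turns monotonically around $R$. Hence, for $i=2,3,4$, the corner $Q_i$ lies strictly between $r_{2i-3}$ and $r_{2i-2}$.

So the $r_j$ cut $P'$ into four equilateral triangles $\Delta_1,\dots,\Delta_4$ with a vertex at $R$, alternating with three parallelograms. The side of $\Delta_i$ opposite to $R$ lies on $Q_iQ_{i+1}$.

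A *cone* at an acute corner $Q$ will mean an equilateral lattice triangle in $P'$ with vertex $Q$ whose two sides at $Q$ lie on $\partial P'$. For $i=2,3,4$, the union of $\Delta_{i-1}$, $\Delta_i$ and the parallelogram between them is a cone at $Q_i$. The triangles $\Delta_1$ and $\Delta_4$ are cones at $Q_1$ and $Q_5$. The cones at $Q_i$ and $Q_{i+1}$ both contain $\Delta_i$.

In case (T), the whole triangle is a cone at each of its corners.

**Step 3. Signs on a cone.** Give a cone of side $h$ lattice coordinates $(i,j)$, with $i,j\ge0$ and $i+j\le h$. For $0<t<h$, consider the segments
$$A_t=\{i=t\},\qquad B_t=\{j=t\},\qquad C_t=\{i+j=t\}.$$
Call the integer $t$ *regular* if these segments lie over lines of $\mathcal L$, they contain no touched vertex, and the vertices $(t,0)$ and $(0,t)$ are plain.

For regular $t$, rule C1 gives each of the three segments a constant co-orientation. We call it positive if it points towards increasing $t$. Rule C3 at $(t,0)$ and $(0,t)$ shows that the three signs agree. Denote this sign by $\varepsilon(t)$. Rule C2 at $(i,j)$ gives:
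$$\text{if }i,\ j,\ i+j\text{ are regular and }\varepsilon(i)=\varepsilon(j),\text{ then }\varepsilon(i+j)=\varepsilon(i).\tag{3}$$

Now take cones at the two ends $Q,Q'$ of a side of length $L$. Suppose that they contain a common triangle of side $D$ based on $QQ'$. Let $\varepsilon,\varepsilon'$ be their signs. The lines through a common vertex on $QQ'$ give
$$\varepsilon(t)=-\varepsilon'(L-t),\tag{4}$$
since moving away from $Q$ means moving towards $Q'$. The lines parallel to $QQ'$ give
$$\varepsilon(t)=\varepsilon'(t)\qquad(0<t<D).\tag{5}$$
Each relation holds whenever its two indices are regular.

**Step 4. The common triangle has $D<2\cdot10^8$.** Suppose not.

Up to the periods of $N\to M(n,s)$, there are six special triangles. So in each family, the lattice lines which are missing or pass through a vertex of a special triangle occupy at most $19$ classes modulo $n$.

If $A_t,B_t,C_t$ lie over none of these lines, then $(t,0)$ and $(0,t)$ are untouched triple vertices with straight sectors. By W4 they are plain, unless one of them carries the sector of gain one. So any $n$ consecutive integers contain at most $3\cdot19+1=58$ irregular indices of a given cone.

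There are more than $60$ primes $g$ between $60$ and $1000$, and their blocks $\{g,2g,\dots,60g\}$ are pairwise disjoint. Hence for each cone at least two blocks consist of regular indices. Choose such a prime $g$ for the first cone, and a different one $g'$ for the second.

By (3), $\varepsilon$ is constant on the block of $g$. If $mg$ is regular and $m>60$, then one of the sixty preceding multiples of $g$ is regular. By (3) and induction, $\varepsilon(mg)=\varepsilon(g)$ for every regular multiple of $g$. The same holds for $\varepsilon'$ and $g'$.

Since $gg'<10^6$, the base of the common triangle contains $117$ consecutive solutions of
$$t\equiv0\pmod g,\qquad t\equiv L\pmod{g'}.$$
At most $116$ of them give an irregular index in one of the cones. So (4) yields $\varepsilon(g)=-\varepsilon'(g')$. Likewise one of the first $117$ multiples of $gg'$ is regular for both cones, and (5) yields $\varepsilon(g)=\varepsilon'(g')$. This is a contradiction.

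**Step 5. The remaining cases.** By Step 4, the triangle in case (T), and each $\Delta_i$ in case (H), has side less than $2\cdot10^8$. So the neighborhood of radius $2$ of the image of $P'$ is small.

A heavy corner lies within distance one of a missing line of the family containing neither of its sides. Three consecutive acute corners involve all three families in this way, so they cannot all be heavy. This excludes (H). In case (T), exactly two corners are heavy, and the third carries the whole gain.

Let $h$ be the side of the triangle. If $h=1$, no swallowtail was removed and $P$ is one face. Flanks are not triangles, so its heavy corners are double and it lies over a special triangle. Then $P$ is tight, and its apex has gain $2$. This is a contradiction.

Let $h\ge2$. After relabelling the families, translating, and possibly changing signs, the two nearby missing lines are $x=0$ and $y=0$, and the triangle is
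$$x\ge a,\qquad y\ge b,\qquad x+y\le a+b+h.$$
Its heavy corners are $(a+h,b)$ and $(a,b+h)$. The first either satisfies $a+h=0$ or is the apex $(1,1)$. The second either satisfies $b+h=0$ or is $(1,1)$.

If the first were $(1,1)$, we would have $b+h\ge3$, and the second could not be heavy. By symmetry neither is $(1,1)$, so $a=b=-h$.

This triangle contains no special triangle, and it meets the missing lines only at two corners. So no vertex is touched. The vertices in the interior of its sides are triple and have gain zero, hence they are plain. Thus all indices $0<t<h$ are regular for the cone at each corner. By (3), each of these cones has constant sign, and then (4) contradicts (5). $\square$

By Propositions 4.1 and 5.1, the left side of (2) is at most zero. So there is no reduced spherical diagram, and Theorem 1.2 is proved.

## §6.- The conjugate arrangement

Let $n$ and $s$ be as in the Main theorem. Put $M=M(n,s)$ and $M^*=M(n,2)$.

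Since $-4s\equiv2\pmod n$, an automorphism of $\mathbb C$ with $\zeta\mapsto\zeta^{-4}$ carries $\mathcal A(n,s)$ to $\mathcal A(n,2)$. Hence $M$ and $M^*$ are isomorphic as schemes, although the isomorphism is not over $\mathbb C$.

By the Riemann existence theorem, their finite coverings correspond, and $\hat G\cong\widehat{\pi_1(M^*)}$. By Artin's comparison theorem [SGA4, XI 4.4], corresponding coverings have isomorphic cohomology with coefficients in $\mathbb F_p$, compatibly with pull-backs.

Let $W\supset M^*$ be the complement of the four lines
$$X=0,\qquad X=\zeta^{-1}Y,\qquad Y=\zeta^{-1}Z,\qquad Z=\zeta X.$$
They are in general position. So $W$ is homotopy equivalent to the $2$-skeleton $E$ of the $3$-torus [H].

**Lemma 6.1.** *There is a map $f:E\to M^*$ whose composition with $M^*\subset W$ induces an isomorphism of fundamental groups.*

*Proof.* For $s=2$, the chamber $x>-1$, $y>-1$, $z>1$ of $\mathcal L$ has three double vertices. A slightly larger open triangle $\Omega$ meets no other line of $\mathcal L$. Let $V$ be the set of points of $N$ with real part in $\Omega$.

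The convex set $\Omega$ meets every cell of the arrangement of these three lines. Comparing the covers by stars, as in §2, shows that $V$ is homotopy equivalent to the complement of their complexifications. So $\pi_1(V)\cong\mathbb Z^3$, generated by meridians.

Their images in $\pi_1(M^*)$ commute and map to a basis of $\pi_1(W)$. Three commuting elements define a map from $E$. $\square$

*Proof of the Main theorem.* The pair $(n,s)$ satisfies $(*)$, so $M$ is an aspherical affine surface. Hence $H^3(G,\mathbb F_p)=0$.

By Lemma 6.1, $\mathbb Z^3$ is a retract of $\pi_1(M^*)$. So $\hat{\mathbb Z}^3$ is a retract of $\hat G$, and $H^3(\hat{\mathbb Z}^3,\mathbb F_p)=\mathbb F_p$ injects into $H^3(\hat G,\mathbb F_p)$. This proves (a).

The group $\pi_2(E)$ is the free $\mathbb Z[\mathbb Z^3]$-module generated by the boundary $\partial c$ of the $3$-cell $c$. The composite $E\to M^*\to W\simeq E$ extends to a self-map of the $3$-torus of degree $\pm1$. It therefore sends $\partial c$ to $\lambda\,\partial c$, where $\lambda$ has augmentation $\pm1$.

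Let $E_p\to E$ be the covering with group $(\mathbb Z/p)^3$, and let $M_p^*\to M^*$ be the covering induced through $W$. The space $E_p$ is the $2$-skeleton of a torus made of $p^3$ cubes. Every $3$-cycle modulo $p$ of this torus is a multiple of the sum of all the cubes, and so has augmentation zero. Thus $\lambda\,\partial c\ne0$ in $H_2(E_p,\mathbb F_p)$.

It follows that $M^*_p$ contains a sphere on which some class $\xi^*\in H^2(M_p^*,\mathbb F_p)$ is non-zero. The sphere lifts to every covering, so $\xi^*$ vanishes on none of them.

Let $M_p\to M$ be the conjugate covering, $G'$ its group, and $\xi$ the class corresponding to $\xi^*$. Then $\xi$ vanishes on no finite covering of $M_p$. Since $M_p$ is aspherical, $\xi$ is a class of the group $G'$. This proves (b).

Every class in $H^2(\widehat{G'},\mathbb F_p)$ vanishes on an open subgroup, so $\xi$ does not come from $\widehat{G'}$. Shapiro's lemma gives the first assertion of (c).

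If the extension defined by $\xi$ were residually finite, it would have a subgroup of finite index meeting $\mathbb Z/p$ trivially. The class $\xi$ would vanish on the image of this subgroup in $G'$, against (b). $\square$

**Corollary 6.2.** *No subgroup of finite index in $G$ is an iterated extension of finitely generated free groups.*

*Proof.* Such an extension is good, and so are its subgroups of finite index [Se1, I.2.6]. Its intersection with $G'$ would thus have a subgroup of finite index on which $\xi$ vanishes. $\square$

**Remark 6.3.** The central arrangement in $\mathbb C^3$ with the same equation has complement $M\times\mathbb C^*$. It is aspherical, and its group $G\times\mathbb Z$ is not good, because it retracts onto $G$.
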